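\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
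\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Sup-norms and subconvexity for definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power saving over the local bound for the sup-norm of Hecke eigenfunctions on compact homogeneous spaces of a definite unitary group, in any rank, over any totally real field, and uniformly in the weight. This includes complex projective spaces, Grassmannians and flag varieties. We also obtain subconvex bounds for central $L$-values on definite $\U(n+1)\times\U(n)$ in which the archimedean parameters need not grow at a common rate. Both results come from a polynomial bound for the mass of a Hecke eigenfunction near an algebraic hypersurface. That bound holds for every reductive group that is compact at infinity, under a local condition that is known for unitary groups and predicted in general by Arthur's conjectures.
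\end{abstract}

\maketitle

\section{Introduction}

\subsection{Eigenfunctions on compact homogeneous spaces}
Compact symmetric spaces are the standard examples on which eigenfunctions are as large as local analysis permits. If an irreducible representation of dimension $d$ occurs in $L^2(G/H)$, then each of its unit vectors is bounded by $d^{1/2}$, and the zonal function attains this value. When $G$ is the group of real points of an algebraic group over $\QQ$, Hecke operators act on the eigenspaces, and their joint eigenfunctions are expected to be much more evenly spread. The sup-norm problem asks for a proof that they save a fixed power of $d$.

Iwaniec and Sarnak \cite{IS} obtained the first saving of this kind, on arithmetic hyperbolic surfaces. In the compact setting, VanderKam \cite{Va} treated the two-sphere, and Blomer and Michel \cite{BMi} treated spheres of dimension two and three over totally real fields. In higher rank most work concerns spaces of noncompact type; see \cite{BMa,BHMM2} for $\GL(n)$. Marshall \cite{Ma} settled the problem for quasi-split real groups that are not isogenous to a product of odd special unitary groups, and he noted that his method would apply to spaces of compact type as well. His condition excludes the dual of $\CC\mathbb{P}^n$ for every $n\geq 2$.

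A related problem is subconvexity for Gan--Gross--Prasad periods. Nelson \cite{Ne} solved it for $\U(n+1)\times\U(n)$, with $\U(n)$ anisotropic, when all differences between the parameters of the two representations at one archimedean place are as large as the largest parameter. Our estimates apply to this problem too.

\subsection{Large subgroups}
Amplification compares the mass of an eigenfunction on a small set with its mass on the Hecke translates of that set. The rational elements that nearly preserve the set lie in a proper algebraic subgroup. Roughly speaking, the usual argument succeeds if this subgroup accounts for less than the square root of the number of cosets in a Hecke operator. This fails for subgroups as large as $\U(n)\times\U(1)$ in $\U(n+1)$. The difficulty is a real one, since large subgroups produce eigenfunctions with power growth \cite{RS,BrM}. De Faveri and Shem-Tov \cite{FS} recently overcame it for certain lifts on hyperbolic $4$-manifolds.

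Our amplifier is not a Hecke operator. We use only that the subgroup in question fixes a vector $w$ in a nontrivial irreducible representation. At each prime $p$ we keep those cosets of a double coset that leave the origin in a direction that is generic with respect to $w$ modulo $p$. An element of the subgroup that carries one such coset to another must fix the origin (Lemma~\ref{separation}). So the size of the subgroup no longer matters. This is an integral form of the free action in the local structure theorem of Brion, Luna and Vust \cite{BLV}.

The discarded cosets may carry almost all of the Hecke eigenvalue, so we cannot treat them as an error term. Instead, we recover the eigenfunction \emph{exactly} from the generic cosets, by applying the Cayley--Hamilton theorem at Iwahori level in each direction separately (Lemma~\ref{relation}). The coefficients in this identity are bounded if no exponent of the Jacquet module decays. For unitary groups that is always the case, even for very non-tempered forms.

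The remaining steps have precedents. We use positivity in place of a spectral expansion, as in the pre-trace inequalities of \cite[Section~3]{BHMM} and \cite{Ma}. The Diophantine treatment of the elements that nearly preserve a tube goes back to \cite{BL,SV}. Our induction on the dimension of a tube is a linear and quantitative version of the induction of Shem-Tov and Silberman \cite{SS}.

\subsection{Main results}
Let $\bG$ be a connected reductive group over $\QQ$ such that $G:=\bG(\RR)$ is compact. Fix a compact open subgroup $K\subset\bG(\Aa_f)$, and equip
\[X:=\bG(\QQ)\backslash\bG(\Aa)/K\]
with its natural probability measure. It is a finite union of quotients of $G$ by finite groups. A \emph{Hecke eigenfunction} is a joint eigenfunction in $L^2(X)$ of the spherical Hecke algebras at all primes outside a fixed finite set. We call $\bG$ a \emph{definite unitary group} if $\bG=\Res_{F/\QQ}\U(\mathcal V)$, where $\mathcal V$ is a totally definite Hermitian space for a CM extension $E/F$.

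Let $V_\lambda$ be the irreducible representation of $G$ with highest weight $\lambda$, and let $d_\lambda$ be its dimension. Let $H\subset G$ be a closed subgroup, and let $\chi$ be a character of $H$ that occurs in $V_\lambda$ with multiplicity $m\geq 1$. We say that a function $\phi$ on $X$ has \emph{type} $(\lambda,\chi)$ if it is $V_\lambda$-isotypic and $\phi(xh)=\chi(h)\phi(x)$ for $h\in H$. The local bound for such a function is
\[\|\phi\|_\infty\ll(md_\lambda)^{1/2}\|\phi\|_2,\]
and it is sharp when $K$ is small. For symmetric spaces, with $\chi$ trivial, we have $m=1$.

\begin{theorem}\label{thm1}
Let $\bG$ be a definite unitary group. Suppose that the Lie algebra of $H$ has nonzero projection to each simple ideal of the Lie algebra of $G$. There is $\delta=\delta(\bG)>0$ such that every Hecke eigenfunction $\phi$ of type $(\lambda,\chi)$ satisfies
\[\|\phi\|_\infty\ll m^{1/2}d_\lambda^{1/2-\delta}\|\phi\|_2.\]
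\end{theorem}

There is no assumption that $\lambda$ is regular or that $\phi$ is tempered. For example, an $L^2$-normalized Hecke eigenfunction on $\CC\mathbb{P}^n$ with Laplace eigenvalue $k^2\geq 1$ is $O(k^{n-1/2-\delta})$. To our knowledge, no power saving was available here for any $n\geq2$.

For the second result, let $\mathcal W\subset\mathcal V$ be totally definite Hermitian spaces of dimensions $n$ and $n+1$. Let $\pi$ and $\sigma$ be automorphic representations of $\U(\mathcal V)$ and $\U(\mathcal W)$, with base changes $\pi_E$ and $\sigma_E$.

\begin{theorem}\label{thm2}
Suppose that $\pi$ and $\sigma$ have nonzero vectors of fixed levels, that they are everywhere tempered, and that $\Hom_{\U(\mathcal W_v)}(\pi_v,\sigma_v)\neq0$ at every place $v$ of $F$. Then, for some $\delta>0$ depending only on $\mathcal V$,
\[L(1/2,\pi_E\times\sigma_E^\vee)\ll(\dim\pi_\infty)^{1-\delta}.\]
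\end{theorem}

To compare this with convexity, write $a_1>b_1>a_2>\dots>b_n>a_{n+1}$ for the interlacing Harish-Chandra parameters of $\pi$ and $\sigma$ at a real place. The analytic conductor $C$ and the dimension satisfy
\[C\asymp\prod_{v\mid\infty}\prod_{i,j}|a_i-b_j|^2,\qquad \dim\pi_\infty\asymp\prod_{v\mid\infty}\prod_{i<j}(a_i-a_j).\]
Assume that, for a fixed $c>0$ and at every real place,
\begin{equation}\label{balanced}
\min(a_j-b_j,\,b_j-a_{j+1})\geq c\,(a_j-a_{j+1}),\qquad 1\leq j\leq n.
\end{equation}
Then $a_i-b_j\asymp_c a_i-a_{j+1}$ for $i\leq j$, and $b_j-a_i\asymp_c a_j-a_i$ for $i>j$. Hence $C\asymp_c(\dim\pi_\infty)^4$, and Theorem~\ref{thm2} gives the subconvex bound
\[L(1/2,\pi_E\times\sigma_E^\vee)\ll_c C^{1/4-\delta/4}.\]
In the definite case, the hypothesis of \cite{Ne} implies \eqref{balanced}, and it also forces all gaps $a_j-a_{j+1}$ at one place to be comparable and those at the other places to be bounded. Here the gaps are arbitrary. For instance, over $F=\QQ$ we may take highest weights $(k,0,\dots,0)$ and $(l,0,\dots,0)$ with $k/3\leq l\leq 2k/3$. The conductor is then of size $k^{4n}$ rather than $k^{2n(n+1)}$.

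Both theorems rest on the following estimate. The condition on exponents is defined in Section~\ref{exponents}.

\begin{theorem}\label{thm3}
Let $\bG$ be any connected reductive group over $\QQ$ with $G$ compact, and let $\cR$ be a finite-dimensional space of real polynomial functions on $G$. There is $\delta=\delta(\bG,\cR)>0$ with the following property. If $\phi$ is a Hecke eigenfunction without decaying exponents, then
\[\int_{\{g\in G\,:\,|P(g)|\leq\eps\|P\|_\infty\}}|\phi(g,y)|^2\,dg\ll\eps^\delta\|\phi\|_2^2\]
for all nonzero $P\in\cR$, all $\eps>0$ and all $y\in\bG(\Aa_f)$.
\end{theorem}

In particular, quantum limits of such eigenfunctions give no mass to any proper real algebraic subset of $G$. The condition on exponents holds for all eigenfunctions on definite unitary groups, and for tempered eigenfunctions on any group. Our proof of Theorem~\ref{thm1} works for any $\bG$ under this condition. We do not know how to remove it in general. The exponents $\delta$ are computable but small, and we have not tried to optimize them.

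\begin{convention}
Implied constants may depend on the groups, on the levels, on the excluded set of primes and on $\cR$. They never depend on the eigenfunction or its weight.
\end{convention}

\section{Setup and notation}\label{setup}

Compact groups carry their Haar probability measures, and inner products are linear in the first variable. We write elements of $\bG(\Aa)$ as $(g,y)$ with $g\in G$ and $y\in\bG(\Aa_f)$. Since $\bG(\QQ)\backslash\bG(\Aa_f)/K$ is finite, we have
\begin{equation}\label{trivial}
\int_G|\phi(g,y)|^2\,dg\ll\|\phi\|_2^2,\qquad \phi\in L^2(X),\quad y\in\bG(\Aa_f).
\end{equation}
The groups $\bG(\QQ)\cap yKy^{-1}$ are finite. By Minkowski's bound for finite groups of rational matrices, their orders are $O(1)$. Therefore
\begin{equation}\label{stab}
\#\{\gamma\in\bG(\QQ):\gamma y=y'\}\ll1,\qquad y,y'\in\bG(\Aa_f)/K.
\end{equation}

We fix a Galois number field $\KK$ over which $\bG$ splits, a split maximal torus $T$ over $\KK$, and opposite Borel subgroups $B=TN$ and $\bar B=T\bar N$. Let $\rho$ be half the sum of the positive roots, and let $J$ be the order of the Weyl group. For each prime $p$ that splits completely in $\KK$, we choose an embedding $\KK\hookrightarrow\QQ_p$. We call such a prime \emph{good} if it is sufficiently large in terms of the fixed data. In particular, at a good prime all these groups have their standard models over $\ZZ_p$, and $K=K_pK^p$ with $K_p=\bG(\ZZ_p)$. We let
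\[I:=N(p\ZZ_p)\,T(\ZZ_p)\,\bar N(\ZZ_p)\]
be the inverse image of $\bar B(\FF_p)$ in $K_p$. Under $\bG(\QQ_p)$, a Hecke eigenfunction $\phi$ generates an irreducible unitary spherical representation $\pi_p$.

An \emph{algebraic modular form} of weight $\lambda$ is a function $f:\bG(\Aa_f)/K\to V_\lambda$ with $f(\gamma y)=\gamma f(y)$ for $\gamma\in\bG(\QQ)$. We write $\|f\|^2$ for the mean of $\|f(y)\|^2$ over $\bG(\QQ)\backslash\bG(\Aa_f)$, so that $\|f(y)\|\ll\|f\|$. For $v\in V_\lambda$ we put
\begin{equation}\label{phifv}
\phi_{f,v}(g,y):=d_\lambda^{1/2}\langle gv,f(y)\rangle.
\end{equation}
Let $(v_l)$ be an orthonormal basis of $V_\lambda$. By the Peter--Weyl theorem, every $V_\lambda$-isotypic function on $X$ is uniquely of the form $\phi=\sum_l\phi_{f_l,v_l}$, and $\|\phi\|_2^2=\sum_l\|f_l\|^2$. Hecke operators act only on the $f_l$. We call $f$ an \emph{eigenform} if the functions $\phi_{f,v}$ are Hecke eigenfunctions.

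\section{Exponents and a Hecke relation}\label{exponents}

Let $p$ be a good prime. The \emph{exponents} of $\pi_p$ are the characters $\xi$ of $T(\QQ_p)$ that occur in its normalized Jacquet module with respect to $N$. We say that $\pi_p$ has \emph{no decaying exponents} if
\begin{equation}\label{nodecay}
|\xi(\mu(p))|\geq1\qquad\text{for every exponent $\xi$ and every dominant cocharacter $\mu$.}
\end{equation}
In this normalization the trivial representation has $\xi(\mu(p))=p^{\langle\rho,\mu\rangle}$. We say that a Hecke eigenfunction or an eigenform has no decaying exponents if \eqref{nodecay} holds at every good prime.

\begin{lemma}\label{induced}
If $\pi_p$ is a constituent of a representation unitarily induced from a unitary character of a parabolic subgroup, then \eqref{nodecay} holds. In particular, it holds if $\pi_p$ is tempered.
\end{lemma}

\begin{proof}
Let $M$ be the standard Levi subgroup in question, and let $\rho_M$ be half the sum of its positive roots. By the geometric lemma \cite[2.12]{BZ}, each exponent satisfies $|\xi(\mu(p))|=p^{\langle s\rho_M,\mu\rangle}$, where $s$ is a Weyl group element that takes the positive roots of $M$ to positive roots. Thus $\langle s\rho_M,\mu\rangle\geq0$. The tempered case is $M=T$.
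\end{proof}

\begin{lemma}\label{unitary}
On a definite unitary group, no Hecke eigenfunction has decaying exponents.
\end{lemma}

\begin{proof}
Let $\pi$ be an automorphic representation to which the eigenfunction has nonzero projection. By \cite[Cor.~5.3]{La} (see also \cite{Sh}, which covers $F=\QQ$), $\pi$ has a base change to the general linear group over $E$. It is compatible with $\pi$ at the unramified split places and with its infinitesimal character, and it is an isobaric sum of conjugate self-dual discrete representations. By \cite{MW}, each summand is a Speh representation built from a unitary cuspidal representation $\tau$ and an integer $r\geq1$. Each $\tau$ is conjugate self-dual, and it is regular algebraic after a twist by a conjugate self-dual Hecke character. Hence $\tau$ is tempered at the finite places \cite[Th.~1.2]{Car}; see also \cite{Cl}.

A good prime $p$ splits completely in $E$, so $\bG(\QQ_p)$ is a product of general linear groups. At a place above $p$, the Speh representation attached to $(\tau,r)$ is induced from the characters $\tau_i\circ\det$ of $\GL(r,\QQ_p)$, where the $\tau_i$ are the unramified unitary characters that induce the local component of $\tau$. By induction in stages, Lemma~\ref{induced} applies to $\pi_p$.
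\end{proof}

\begin{remark}
By Casselman's criterion, \eqref{nodecay} says that the Iwahori--Matsumoto dual of $\pi_p$ is tempered. Arthur's conjectures predict this for the unramified components of all discrete automorphic representations. We make no use of this prediction.
\end{remark}

The next lemma recovers the spherical vector from its translates in any prescribed set of directions.

\begin{lemma}\label{relation}
Suppose that $\pi_p$ has no decaying exponents, and let $v_0$ be a spherical vector. Let $\mu$ be a dominant cocharacter, and put $t:=\mu(p)$. There are complex numbers $c_1,\dots,c_J$ with $|c_j|\leq2^J$ such that, for every nonempty $\Omega\subset K_p$ with $\Omega I=\Omega$,
\[v_0=\sum_{j=1}^J\frac{c_j\,p^{j\langle\rho,\mu\rangle}}{\vol(\Omega)}\int_\Omega\pi_p(kt^j)v_0\,dk.\]
\end{lemma}

\begin{proof}
For $j\geq1$, define an operator on $\pi_p^I$ by
\[U_jv:=p^{j\langle\rho,\mu\rangle}\int_I\pi_p(ht^j)v\,dh=p^{j\langle\rho,\mu\rangle}\int_{N(p\ZZ_p)}\pi_p(nt^j)v\,dn.\]
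The two integrals agree because $t^{-j}\bar B(\ZZ_p)t^j\subset I$. Since $tN(p\ZZ_p)t^{-1}\subset N(p\ZZ_p)$, the second one shows that $U_j=U_1^j$. It also shows that the projection from $\pi_p^I$ to the Jacquet module takes $U_1$ to the normalized action of $t$.

This projection is injective. Indeed, its kernel is annihilated by a power of the corresponding operator for a strictly dominant cocharacter, and that operator is invertible, as is every double coset in the Iwahori--Hecke algebra. Moreover, $\pi_p$ embeds in an unramified principal series, so its Jacquet module has dimension at most $J$; see \cite[Section~2]{Cas}.

It follows that $U_1$ has at most $J$ eigenvalues $\alpha$, counted with multiplicity, and $|\alpha|\geq1$ for each of them by \eqref{nodecay}. The Cayley--Hamilton theorem gives $\prod_\alpha(1-\alpha^{-1}U_1)=0$. Expanding, we get $v_0=\sum_{j=1}^Jc_jU_jv_0$ with $|c_j|\leq2^J$. We apply $\pi_p(k)$ to this identity and average over $k\in\Omega$. The integral over $I$ is absorbed, because $\Omega I=\Omega$.
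\end{proof}

\section{Generic directions}\label{generic}

In this section and the next, $V$ is a fixed nontrivial irreducible representation of $\bG$ over $\KK$. The implied constants and the lower bound for good primes may depend on $V$.

Let $\omega\neq0$ be the highest weight of $V$. We fix a basis of weight vectors, denote the highest one by $v_\omega$, and write $\ell(v)$ for the $v_\omega$-coordinate of $v$. At a good prime, the $\ZZ_p$-span $V(\ZZ_p)$ of the basis is stable under $K_p$. We write $\|\cdot\|_p$ for the associated maximum norm.

We fix a dominant cocharacter $\mu=\mu_V$ such that $\langle\omega,\mu\rangle>0$ and, for each simple root $\alpha$,
\[\langle\alpha,\mu\rangle=0\quad\Longleftrightarrow\quad\langle\omega,\alpha^\vee\rangle=0.\]
For instance, we can take a positive multiple of the vector dual to $\omega$ under a rational Weyl-invariant inner product. Let $Q=MU$ be the standard parabolic subgroup attached to $\mu$, and let $\bar U$ be the opposite unipotent radical, with Lie algebra $\bar{\mathfrak u}$. Then $Q$ is the stabilizer of the line through $v_\omega$. By the Bruhat decomposition, the same is true over $\FF_p$. The map $Z\mapsto Zv_\omega$ is injective on $\bar{\mathfrak u}$, and it remains so modulo a good prime.

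Let $V_i$ be the subspace of $V$ on which $t:=\mu(p)$ acts by $p^{\langle\omega,\mu\rangle-i}$. Since $v_\omega$ generates $V$ under $\bar{\mathfrak u}$, we have $V=\bigoplus_{i\geq0}V_i$, and $V_0$ is the line through $v_\omega$. Hence
\begin{equation}\label{contract}
p^{j\langle\omega,\mu\rangle}t^{-j}v\equiv\ell(v)v_\omega\pmod{pV(\ZZ_p)},\qquad v\in V(\ZZ_p),\quad j\geq1.
\end{equation}

Now let $w\in V(\QQ_p)$ satisfy $\|w\|_p=1$. We define
\[\Omega:=\{k\in K_p:\ell(k^{-1}w)\in\ZZ_p^\times\},\qquad \cY_j:=\Omega\,t^jK_p/K_p\quad(j\geq1),\]
and we let $\cY_0$ consist of the trivial coset.

\begin{lemma}\label{measure}
We have $\Omega I=\Omega$ and $\vol(\Omega)\geq1/2$.
\end{lemma}

\begin{proof}
The functional $\ell$ is an eigenvector for $\bar B$, which gives the first claim. As $V$ is irreducible and $\bar BN$ is dense in $\bG$, the functionals $\ell\circ n$ with $n\in N$ span $V^*$. In coordinates on the root subgroups, $n\mapsto\ell\circ n$ is thus a polynomial whose coefficients span $V^*$. They still span modulo a good prime. Therefore $n\mapsto\ell(nw)$ reduces to a nonzero polynomial of bounded degree over $\FF_p$, and it vanishes on a proportion $O(1/p)$ of $N(\FF_p)$. The complement of $\bar B(\FF_p)N(\FF_p)$ makes up a proportion $O(1/p)$ of $\bG(\FF_p)$. So $\vol(\Omega)=1-O(1/p)$, uniformly in $w$.
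\end{proof}

\begin{lemma}\label{separation}
Suppose that $\gamma\in\bG(\QQ_p)$ fixes $w$ and maps an element of $\cY_j$ to an element of $\cY_{j'}$, where $j,j'\geq0$. Then $j=j'$ and $\gamma\in K_p$.
\end{lemma}

\begin{proof}
By \eqref{contract}, we have $\|y^{-1}w\|_p=p^{j\langle\omega,\mu\rangle}$ for $y\in\cY_j$. The left hand side does not change when $y$ is replaced by $\gamma y$, so $j=j'$. The case $j=0$ is now clear.

Let $j\geq1$, and write $\gamma k_1t^j=k_2t^j\kappa$ with $k_1,k_2\in\Omega$ and $\kappa\in K_p$. The vectors $w_1:=k_1^{-1}w$ and $w_2:=k_2^{-1}w$ are integral, and $\ell(w_1)$ and $\ell(w_2)$ are units. The element
\[g:=k_2^{-1}\gamma k_1=t^j\kappa t^{-j}\]
maps $w_1$ to $w_2$, that is, $\kappa t^{-j}w_1=t^{-j}w_2$. By \eqref{contract}, the reduction of $\kappa$ preserves the line through $v_\omega$, so it lies in $Q(\FF_p)$. Consequently $\kappa\in\bar U(p\ZZ_p)M(\ZZ_p)U(\ZZ_p)$. Conjugating by $t^j$, we obtain
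\[g=\bar u\,m_0\,u,\qquad \bar u\in\bar U(\QQ_p),\quad m_0\in M(\ZZ_p),\quad u\in U(p\ZZ_p).\]
The vector $w_3:=m_0uw_1$ is integral, $\ell(w_3)$ is a unit, and $\bar uw_3=w_2$.

It remains to show that $\bar u$ is integral. Write $\bar u=\exp(Z_1+Z_2+\cdots)$, where $Z_i\in\bar{\mathfrak u}(\QQ_p)$ has weight $-i$ under $\mu$, and suppose that $Z_1,\dots,Z_{i-1}$ are integral. The $V_i$-component of $\bar uw_3$ equals $\ell(w_3)Z_iv_\omega$ plus terms that involve only $w_3$ and $Z_1,\dots,Z_{i-1}$. These terms are integral, because $p$ does not divide the finitely many factorials that occur. Hence $Z_iv_\omega$ is integral. Since $Z\mapsto Zv_\omega$ is injective modulo $p$, so is $Z_i$. By induction $\bar u\in\bar U(\ZZ_p)$. Thus $g$ and $\gamma$ lie in $K_p$.
\end{proof}

\section{The amplifier}\label{amplifier}

Let $L$ be sufficiently large, and let $\cP$ be the set of good primes in $[L,2L]$. By the Chebotarev density theorem, $\#\cP\gg L/\log L$. We put
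\[\cS(L,V):=\bigcup_{p\in\cP}\ \bigcup_{j=1}^JK\mu_V(p)^jK/K\ \subset\ \bG(\Aa_f)/K,\]
where $\mu_V(p)$ is placed at the prime $p$. For a finitely supported function $a$ on $\bG(\Aa_f)/K$ and $\gamma\in\bG(\QQ)$, we write
\[b_a(\gamma):=\sum_y|a(y)a(\gamma^{-1}y)|.\]

\begin{lemma}\label{amp}
Let $\phi$ be a Hecke eigenfunction without decaying exponents, and let $w\in V(\KK)$ be nonzero. There is a function $a$ supported on $\cS(L,V)$ such that
\begin{equation}\label{reproduce}
\phi(g,1)=\sum_ya(y)\phi(g,y)\qquad\text{for almost all $g\in G$},
\end{equation}
and
\begin{equation}\label{ampbounds}
\sum_y|a(y)|^2\ll1,\qquad\sum_{\substack{\gamma\in\bG(\QQ)\\ \gamma w=w}}b_a(\gamma)\ll\frac{\log L}{L}.
\end{equation}
The implied constants do not depend on $w$.
\end{lemma}

\begin{proof}
For $p\in\cP$, we scale $w$ to have $p$-adic norm $1$, and we form $\Omega$ and $\cY_j$ as in Section~\ref{generic}. Lemma~\ref{relation} gives $\phi=\sum_ya_p(y)\pi_p(y)\phi$, where $a_p$ is supported on $\cY_1\cup\dots\cup\cY_J$ and
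\[a_p(y)=c_j\,p^{j\langle\rho,\mu\rangle}\,\frac{\vol\{k\in\Omega:kt^jK_p=y\}}{\vol(\Omega)},\qquad y\in\cY_j.\]
The number $n_j$ of cosets in $K_pt^jK_p/K_p$ satisfies
\[n_j\geq[N(\ZZ_p):t^jN(\ZZ_p)t^{-j}]=p^{2j\langle\rho,\mu\rangle}.\]
By Lemma~\ref{measure} we have $|a_p(y)|\leq2^{J+1}p^{j\langle\rho,\mu\rangle}/n_j$ on $\cY_j$. Hence $\sum_y|a_p(y)|^2\ll1$.

We regard $a_p$ as a function on $\bG(\Aa_f)/K$, supported on cosets that are trivial away from $p$, and we put $a:=(\#\cP)^{-1}\sum_{p\in\cP}a_p$. Then \eqref{reproduce} holds. The $a_p$ have disjoint supports, so
\begin{equation}\label{l2}
\sum_y|a(y)|^2\ll(\#\cP)^{-1}.
\end{equation}

Suppose that $\gamma w=w$ and that $\gamma$ maps a point in the support of $a_p$ to a point in the support of $a_q$. If $p\neq q$, then at the prime $p$ it maps an element of some $\cY_j$ with $j\geq1$ into $\cY_0$, contrary to Lemma~\ref{separation}. So $p=q$. Then $\gamma\in K_p$ by the same lemma, and $\gamma\in K^p$ because both cosets are trivial away from $p$. Thus only elements of the finite group $\bG(\QQ)\cap K$ contribute to the second sum in \eqref{ampbounds}. By the Cauchy--Schwarz inequality, each contribution is bounded by \eqref{l2}.
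\end{proof}

We shall insert this amplifier into the following form of the pre-trace inequality.

\begin{lemma}\label{pretrace}
For $\phi\in L^2(X)$, $\psi\in L^2(G)$ and finitely supported $a$, we have
\[\biggl|\sum_ya(y)\int_G\phi(g,y)\overline{\psi(g)}\,dg\biggr|^2\ll\|\phi\|_2^2\sum_{\gamma\in\bG(\QQ)}b_a(\gamma)\int_G|\psi(g)\psi(\gamma^{-1}g)|\,dg.\]
\end{lemma}

\begin{proof}
Put $\Psi(g,y):=\sum_{\gamma\in\bG(\QQ)}\psi(\gamma^{-1}g)\overline{a(\gamma^{-1}y)}$. By unfolding, the left hand side is a fixed multiple of $|\langle\phi,\Psi\rangle|^2\leq\|\phi\|_2^2\|\Psi\|_2^2$. We unfold $\|\Psi\|_2^2$ as well and take absolute values.
\end{proof}

\section{Tubes and their overlaps}\label{tubes}

We now replace the hypersurfaces in Theorem~\ref{thm3} by linear subspaces. After enlarging $\cR$, we may assume that it contains the constants and is the real span of a finite-dimensional subspace of $\QQ[\bG]$ that is stable under left translations. The dual of that subspace is a representation $\cE$ of $\bG$ over $\QQ$. If $e\in\cE$ is evaluation at the identity, then $ge$ is evaluation at $g$. The vectors $ge$ with $g\in G$ span $\cE_\RR$, since $G$ is Zariski dense in $\bG$. We choose a $G$-invariant inner product on $\cE_\RR$ with $\|e\|=1$, and we use the Hilbert--Schmidt norm on $\End(\cE_\RR)$.

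For a subspace $A\subset\cE_\RR$, we define the tube
\[\cT(A,\eps):=\{g\in G:\dist(ge,A)\leq\eps\}.\]
Note that $\gamma\cT(A,\eps)=\cT(\gamma A,\eps)$ for $\gamma\in G$. Every nonzero $P\in\cR$ has the form $P(g)=\langle ge,v\rangle$ with $\|v\|\geq\|P\|_\infty$, and then
\begin{equation}\label{sublevel}
\{g\in G:|P(g)|\leq\eps\|P\|_\infty\}\subset\cT(v^\perp,\eps).
\end{equation}

The group $\bG$ acts on $\End(\cE)$ by conjugation. Let $W$ be the unique $\bG$-stable complement of the invariants. It is defined over $\QQ$, and we fix a decomposition of $W\otimes\KK$ into irreducible summands, all of which are nontrivial. Let $\Pi_A$ be the orthogonal projection onto $A$, and let $w_A$ be its component in $W_\RR$. Then
\begin{equation}\label{move}
\gamma w_A-w_A=\Pi_{\gamma A}-\Pi_A,\qquad\gamma\in G.
\end{equation}

\begin{lemma}\label{geometry}
There is a constant $c_0>0$ such that the following hold for every proper subspace $A\subset\cE_\RR$.
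\begin{itemize}
\item[(a)] If $\cT(A,c_0)$ is nonempty, then $\|w_A\|\geq c_0$.
\item[(b)] Let $0<\eta\leq 1$ and $\gamma\in G$. If $\|\gamma w_A-w_A\|\geq\eta$, then there is a subspace $A'$ of dimension $\dim A-1$ such that
\[\cT(A,\eps)\cap\gamma\cT(A,\eps)\subset\cT\bigl(A',\eps/(c_0\eta)\bigr)\qquad\text{for all $\eps>0$}.\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The orbit $Ge$ spans $\cE_\RR$. By compactness, $\max_g\dist(ge,A)\geq3c_0$ for all proper subspaces $A$, if $c_0$ is small enough. On the other hand, $\dist(ge,A)=\|e-\Pi_{g^{-1}A}e\|$ varies by at most $2\|w_A\|$ as $g$ varies, by \eqref{move}. This gives the claim.

(b) Since $A$ and $\gamma A$ have the same dimension,
\[\eta^2\leq\|\Pi_A-\Pi_{\gamma A}\|^2=2\|\Pi_A(1-\Pi_{\gamma A})\|^2.\]
So there is a unit vector $\nu\perp\gamma A$ with $\|\Pi_A\nu\|\gg\eta$. Let $A'$ be the orthogonal complement of $\Pi_A\nu$ in $A$. If $x$ lies within $\eps$ of both $A$ and $\gamma A$, then
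\[|\langle\Pi_Ax,\Pi_A\nu\rangle|=|\langle\Pi_Ax,\nu\rangle|\leq2\eps.\]
Hence $\dist(x,A')\ll\eps/\eta$, and we decrease $c_0$ if necessary.
\end{proof}

Let $\cS(L)$ be the union of the sets $\cS(L,V)$ over the irreducible summands $V$ of $W\otimes\KK$, and put
\[\Gamma(L):=\{\gamma\in\bG(\QQ):\gamma\cS(L)\cap\cS(L)\neq\emptyset\}.\]
We fix a basis of $W$ over $\QQ$. Each $\gamma\in\Gamma(L)$ lies in $y'Ky^{-1}$ for some $y,y'\in\cS(L)$, and only finitely many cocharacters occur in $\cS(L)$. So there is $C_1\geq1$, depending only on $\bG$ and $\cR$, with the following properties for large $L$. We have $\#\cS(L)\leq L^{C_1}$, and the entries of the matrix of any $\gamma\in\Gamma(L)$ on $W$ have a common denominator at most $L^{C_1}$. We set
\begin{equation}\label{eta}
\eta:=L^{-1-C_1\dim W}.
\end{equation}

\begin{lemma}\label{rational}
Let $L$ be sufficiently large, and suppose that $\|w_A\|\geq c_0$. Then the elements of
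\[\Sigma:=\{\gamma\in\Gamma(L):\|\gamma w_A-w_A\|<\eta\}\]
have a common nonzero fixed vector in one of the irreducible summands of $W\otimes\KK$.
\end{lemma}

\begin{proof}
It suffices to find a common nonzero fixed vector in $W$, because we can then project it to a summand. If there is none, then the rows of the matrices $\gamma-1$ with $\gamma\in\Sigma$ include $\dim W$ linearly independent ones. They form a square matrix $D$ with $\|Dw_A\|\ll\eta$. The entries of $D$ are bounded, since $G$ is compact. Its determinant is a nonzero rational number with denominator at most $L^{C_1\dim W}$. By Cramer's rule,
\[\|w_A\|\ll\eta L^{C_1\dim W}=L^{-1},\]
which is impossible for large $L$.
\end{proof}

\section{Non-concentration}

In this section we prove Theorem~\ref{thm3}. The space $\cR$ is stable under left translation by $\bG(\QQ)$, so it suffices to treat finitely many $y$. Replacing $\phi$ by a right translate and $K$ by a conjugate affects only finitely many primes. We may therefore assume that $y=1$, and also that $\|\phi\|_2=1$.

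For $0\leq r<\dim\cE$, put
\[M_r(\eps):=\sup_{\dim A=r}\int_{\cT(A,\eps)}|\phi(g,1)|^2\,dg.\]
In view of \eqref{sublevel}, it suffices to find $0<\delta_r\leq1$ such that
\begin{equation}\label{goal}
M_r(\eps)\ll\eps^{\delta_r},\qquad\eps>0.
\end{equation}
By \eqref{trivial}, we only need to consider small $\eps$. We use induction on $r$. The case $r=0$ is clear, since $\cT(0,\eps)$ is empty for $\eps<1$.

Let $A$ have dimension $r\geq1$, let $\eps\leq c_0$, and suppose that $\cT:=\cT(A,\eps)$ is nonempty. Let $L$ be large. By Lemma~\ref{geometry}(a) and Lemma~\ref{rational}, the set $\Sigma$ fixes a nonzero vector $w$ in an irreducible summand $V$ of $W\otimes\KK$. Let $a$ be the amplifier that Lemma~\ref{amp} attaches to $\phi$, $V$ and $w$. It is supported on $\cS(L)$, so $b_a$ is supported on $\Gamma(L)$.

Put $\psi(g):=\phi(g,1)\mathbf 1_\cT(g)$, so that $\|\psi\|_2\ll1$. By \eqref{reproduce} and Lemma~\ref{pretrace},
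\begin{equation}\label{main}
\biggl(\int_\cT|\phi(g,1)|^2\,dg\biggr)^2\ll\sum_{\gamma\in\Gamma(L)}b_a(\gamma)\int_G|\psi(g)\psi(\gamma^{-1}g)|\,dg.
\end{equation}
The elements of $\Sigma$ contribute $O(L^{-1}\log L)$ by \eqref{ampbounds}. For every other $\gamma$, the integrand is supported on $\cT\cap\gamma\cT$. By the Cauchy--Schwarz inequality and Lemma~\ref{geometry}(b), the integral is then
\[\ll M_{r-1}\bigl(\eps/(c_0\eta)\bigr)^{1/2}\ll(\eps/\eta)^{\delta_{r-1}/2}.\]
Moreover, \eqref{stab} and \eqref{ampbounds} give
\[\sum_\gamma b_a(\gamma)\ll\Bigl(\sum_y|a(y)|\Bigr)^2\ll\#\cS(L)\leq L^{C_1}.\]
Recalling \eqref{eta}, we see that the right hand side of \eqref{main} is
\[\ll L^{-1/2}+L^{C_2}\eps^{\delta_{r-1}/2},\qquad C_2:=1+C_1+C_1\dim W.\]
We choose $L:=\eps^{-\delta_{r-1}/(4C_2)}$, which is large when $\eps$ is small. This yields \eqref{goal} with $\delta_r:=\delta_{r-1}/(16C_2)$, and Theorem~\ref{thm3} follows.

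\section{Sup-norms and central values}

\subsection{Weight vectors}
Let $\mg$ be the Lie algebra of $G$, with a fixed invariant inner product, and let $\mg_i$ be its simple ideals. Let $v_\lambda\in V_\lambda$ be a unit highest weight vector. We view $\lambda$ as the real linear form on $\mg$ given by $\langle Yv_\lambda,v_\lambda\rangle=\sqrt{-1}\,\lambda(Y)$. We write $\lambda_i$ and $Y_i$ for the components of $\lambda$ and $Y$ along $\mg_i$.

\begin{lemma}\label{weight}
There is $\delta'=\delta'(\bG)>0$ with the following property. Let $f$ be an eigenform of weight $\lambda$ without decaying exponents. Let $Y\in\mg$ with $\|Y\|\leq1$, and let $u\in V_\lambda$ be a unit eigenvector of $Y$. Then, for all $y\in\bG(\Aa_f)$,
\[\langle u,f(y)\rangle\ll(1+\Lambda)^{-\delta'}\|f\|,\qquad\Lambda:=\sum_i\|\lambda_i\|\,\|Y_i\|.\]
\end{lemma}

\begin{proof}
We may assume that $\|f\|=1$ and $\Lambda\geq1$. Write $Yu=\sqrt{-1}\,\theta u$ with $\theta\in\RR$, and put
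\[\psi(g):=d_\lambda^{1/2}\langle gv_\lambda,u\rangle,\qquad P(g):=\lambda(\Ad(g^{-1})Y)-\theta.\]
Then $\|\psi\|_2=1$. The function $P$ lies in the fixed space $\cR$ spanned by the constants and the matrix coefficients of $\Ad$. By Schur orthogonality,
\begin{equation}\label{Plarge}
\|P\|_\infty^2\geq\|P\|_2^2\geq\sum_i\frac{\|\lambda_i\|^2\|Y_i\|^2}{\dim\mg_i}\gg\Lambda^2.
\end{equation}

We show that $\psi$ is concentrated where $P$ is small. For fixed root vectors $X_{-\alpha}$, the root decomposition gives
\[(\Ad(g^{-1})Y)v_\lambda=\sqrt{-1}\,\lambda(\Ad(g^{-1})Y)v_\lambda+\sum_{\alpha>0}z_\alpha(g)X_{-\alpha}v_\lambda.\]
If $\alpha$ is a root of $\mg_i$, then $z_\alpha(g)\ll\|Y_i\|$ and $\|X_{-\alpha}v_\lambda\|^2\ll\langle\lambda,\alpha^\vee\rangle\ll\|\lambda_i\|$. We apply $g$ and pair with $u$. As $Y$ is skew-adjoint, we get
\[|P(g)\psi(g)|\leq d_\lambda^{1/2}\sum_{\alpha>0}|z_\alpha(g)|\,|\langle gX_{-\alpha}v_\lambda,u\rangle|.\]
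Another application of Schur orthogonality yields
\begin{equation}\label{variance}
\|P\psi\|_2^2\ll\sum_i\|\lambda_i\|\,\|Y_i\|^2\leq\Lambda.
\end{equation}

Finally, with $\phi:=\phi_{f,v_\lambda}$ as in \eqref{phifv}, we have
\[\langle u,f(y)\rangle=\int_G\phi(g,y)\overline{\psi(g)}\,dg.\]
We split the integral according to whether $|P|\leq\Lambda^{3/4}$, and we apply the Cauchy--Schwarz inequality to each part. The first part is $O(\Lambda^{-\delta/8})$ by \eqref{Plarge} and Theorem~\ref{thm3}. The second is $O(\Lambda^{-1/4})$ by \eqref{trivial} and \eqref{variance}.
\end{proof}

Suppose that $i$ is an index for which $\|\lambda_i\|$ is maximal, and that $\|Y_i\|\gg1$. Weyl's dimension formula gives $d_\lambda\ll(1+\Lambda)^{\dim G}$. In this situation, Lemma~\ref{weight} implies
\begin{equation}\label{deloc}
\langle u,f(y)\rangle\ll d_\lambda^{-\delta''}\|u\|\,\|f\|,\qquad\delta'':=\delta'/\dim G,
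\end{equation}
for every eigenvector $u$ of $Y$.

\subsection{The sup-norm bound}
We prove Theorem~\ref{thm1}. We may assume that $G$ is not abelian, since otherwise $d_\lambda=1$. By Lemma~\ref{unitary}, $\phi$ has no decaying exponents. This is the only point where we use that $\bG$ is unitary.

Let $v_1,\dots,v_m$ be an orthonormal basis of the $\chi$-eigenspace of $H$ in $V_\lambda$. Then $\phi=\sum_{l=1}^m\phi_{f_l,v_l}$, where each nonzero $f_l$ is an eigenform with the same eigenvalues as $\phi$. Choose $i$ with $\|\lambda_i\|$ maximal. By assumption, the Lie algebra of $H$ contains a unit vector $Y$ with $Y_i\neq0$, and we can choose it to depend only on $i$. For $g\in G$, the vector $gv_l$ is an eigenvector of $\Ad(g)Y$, whose components have the same norms as those of $Y$. Hence \eqref{deloc} gives
\[|\phi(g,y)|\leq d_\lambda^{1/2}\sum_{l=1}^m|\langle gv_l,f_l(y)\rangle|\ll d_\lambda^{1/2-\delta''}\sum_{l=1}^m\|f_l\|\leq m^{1/2}d_\lambda^{1/2-\delta''}\|\phi\|_2.\]
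This proves Theorem~\ref{thm1}.

\subsection{The subconvex bound}
We prove Theorem~\ref{thm2}. Let $\bG$ and $\bH$ be the restrictions of scalars of $\U(\mathcal V)$ and $\U(\mathcal W)$, and put $d_\pi:=\dim\pi_\infty$ and $d_\sigma:=\dim\sigma_\infty$. Fix a finite set $S$ of places of $F$, containing the real ones, outside which all the data are unramified. For $\varphi_v\in\pi_v$ and $\varphi'_v\in\sigma_v$, the local period is
\[\alpha_v:=\int_{\U(\mathcal W_v)}\langle\pi_v(h)\varphi_v,\varphi_v\rangle\,\overline{\langle\sigma_v(h)\varphi'_v,\varphi'_v\rangle}\,dh.\]
We use three known facts, which also underlie \cite[Cor.~1.2]{Ne}.

First, the Ichino--Ikeda formula holds for everywhere tempered $\pi$ and $\sigma$ \cite{BLZZ}, \cite[\S1.1.6]{BCZ}. For factorizable unit vectors $\varphi\in\pi$ and $\varphi'\in\sigma$ that are spherical outside $S$, it gives
\begin{equation}\label{II}
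\biggl|\int_{\bH(\QQ)\backslash\bH(\Aa)}\varphi\,\overline{\varphi'}\biggr|^2\asymp\frac{L^S(1/2,\pi_E\times\sigma_E^\vee)}{L^S(1,\pi,\Ad)L^S(1,\sigma,\Ad)}\prod_{v\in S}\alpha_v.
\end{equation}

Second, distinction at a finite place $v\in S$ is uniform. As $(\pi_v,\sigma_v)$ runs over the distinguished tempered pairs with nonzero vectors of given levels, there are unit vectors with $\alpha_v\gg1$ that are invariant under fixed compact open subgroups; see \cite{BP,NV,Ne}. We choose such vectors, and we shrink the levels at $S$ accordingly, once and for all.

Third, temperedness and the Phragm\'en--Lindel\"of principle bound the adjoint $L$-values in \eqref{II} by any fixed positive power of their conductors; see the proof of \cite[Cor.~1.2]{Ne}. By interlacing, these conductors are $\ll d_\pi^{O(1)}$. Temperedness also shows that the factors of $L(1/2,\pi_E\times\sigma_E^\vee)$ at the finite places of $S$ are $O(1)$.

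At infinity, we identify $\pi_\infty$ with $V_\lambda$, and $\sigma_\infty$ with an irreducible $\bH(\RR)$-subspace $V'\subset V_\lambda$. We take the same unit vector $v\in V'$ in both representations. Then $\varphi=\phi_{f,v}$ and $\varphi'=\phi_{f',v}$, where $f$ and $f'$ are eigenforms of norm one on $\bG$ and $\bH$, with values in $V_\lambda$ and $V'$. Schur orthogonality on $\bH(\RR)$ gives $\prod_{v\mid\infty}\alpha_v=1/d_\sigma$ and
\[\int_{\bH(\QQ)\backslash\bH(\Aa)}\varphi\,\overline{\varphi'}=\Bigl(\frac{d_\pi}{d_\sigma}\Bigr)^{1/2}\int_{\bH(\QQ)\backslash\bH(\Aa_f)}\langle f'(y),f(y)\rangle\,dy.\]
Hence, for any $\eps>0$,
\begin{equation}\label{last}
L(1/2,\pi_E\times\sigma_E^\vee)\ll_\eps d_\pi^{1+\eps}\max_y|\langle f'(y),f(y)\rangle|^2.
\end{equation}

As in the volume estimates of \cite{Ne}, it is enough to use the center of the smaller group. Choose a real place at which the component of $\lambda$ along $\mathfrak{su}(n+1)$ has maximal norm, and let $Y$ be a unit vector in the center of $\mathfrak u(n)\subset\mathfrak u(n+1)$ at that place. Its projection to $\mathfrak{su}(n+1)$ is nonzero. By Schur's lemma, $Y$ acts on $V'$ by a scalar. The form $f$ has no decaying exponents by Lemma~\ref{induced}, so \eqref{deloc} applies with $u=f'(y)$. The right hand side of \eqref{last} is therefore $\ll_\eps d_\pi^{1+\eps-2\delta''}$. Taking $\eps=\delta''$ completes the proof of Theorem~\ref{thm2}.

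\end{document}
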